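# Refined curve counting on surfaces: the Göttsche–Shende formula, its tropical form, and the series $B_1,B_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the vanishing and generating-function conjectures of Göttsche and Shende for $\chi_y$-refined curve counts on every smooth projective surface. We give closed formulas for their two undetermined series. At $y=1$ these determine the series $B_1,B_2$ of the Göttsche–Yau–Zaslow formula. We prove the conjecture of Block and Göttsche that the $\chi_y$-refined counts equal the tropical refined Severi degrees for every $\delta$-very ample line bundle on a smooth toric surface. As an application we compute the asymptotic refined invariants of Blomme and Mével in all genera. They are universal, but the conjectured quasi-modularity fails.

## 1. Introduction

### 1.1. The invariants

Let $S$ be a smooth complex projective surface with canonical class $K$. Let $L$ be a line bundle and $g=1+L(L+K)/2$. If $L$ is $\delta$-very ample and $\mathbb P^\delta\subset|L|$ is general, the relative Hilbert schemes $\mathcal C^{[n]}$ of the universal curve are smooth. Göttsche and Shende [GS1] define $n^i_\delta(y)$ by
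$$\sum_{n}\chi_{-y}(\mathcal C^{[n]})\,p^n=\big((1-p)(1-yp)\big)^{g-1}\sum_{i\ge0}n^i_\delta(y)\,Q^i,\qquad Q=\frac{p}{(1-p)(1-yp)}.$$
For arbitrary $L$, the left side is defined by the integral (4.1) below. The *refined invariant* is $\widetilde N^\delta=y^{-\delta}n_\delta^\delta$, and we put $\widetilde N_{S,L}(t)=\sum_\delta\widetilde N^\delta t^\delta$. For $\delta$-very ample $L$, the value $\widetilde N^\delta(1)$ is the number of $\delta$-nodal curves in $\mathbb P^\delta$ [KST].

For a convex lattice polygon $\Delta$, the *refined Severi degree* $N^{\Delta,\delta}(y)$ counts possibly reducible tropical curves through $|\Delta\cap\mathbb Z^2|-1-\delta$ general points with Block–Göttsche multiplicities [BG1]. It is independent of the points [IM]. Put $N_\Delta(t)=\sum_\delta N^{\Delta,\delta}t^\delta$.

### 1.2. Previous results

At $y=1$, formula (1.1) below was conjectured by Göttsche [Gö] and proved by Tzeng [Tz], with $B_1,B_2$ undetermined. Their coefficients can be computed recursively. Finding these two series is "problem number one" in Kleiman's list [Kl], and the recent survey [BD] still describes them as unknown.

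For general $y$, the vanishing of $n_\delta^i$ for $i>\delta$ and the existence of a formula (1.1) are Conjectures 40 and 67 of [GS1]. Both were proved when $K$ is numerically trivial [GS1, GS2]. For other surfaces the formula was verified modulo $q^{11}$.

The equality $N^{\Delta,\delta}=\widetilde N^\delta$ was conjectured in [GS1] for the plane and ruled surfaces, and in [BG1, Conjecture 2.12] for all smooth toric surfaces. It was verified for the plane with $\delta\le10$ [BG1]. Göttsche and Kikwai [GK] proved multiplicativity of the tropical series for the plane and ruled surfaces. Nicaise, Payne and Schroeter [NPS] interpreted Block–Göttsche multiplicities as $\chi_y$-genera in genus one.

Brugallé and Jaramillo Puentes [BJ] found that, in fixed genus, the leading coefficients of the tropical invariants are eventually polynomial in $L$. Mével [Mé] and Blomme–Mével [BM] computed these *asymptotic refined invariants* in genus at most one and in codegree at most one. Blomme and Mével conjectured universality and quasi-modularity in every genus.

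### 1.3. New results

Put $[r]=\frac{y^{r/2}-y^{-r/2}}{y^{1/2}-y^{-1/2}}$, $\kappa=y-2+y^{-1}$ and $D=q\,\partial_q$. The variables $t$ and $q$ are always related by
$$t=\widetilde{DG}_2=\sum_{r,\ell\ge1}\ell\,[r]^2q^{r\ell}.$$
Let $\widetilde\Delta=q\prod_{n\ge1}(1-q^n)^{20}(1-yq^n)^2(1-y^{-1}q^n)^2$, and define
$$V_n(z_1,\dots,z_n)=\sum_{r,\ell\ge1}r^{n-1}[r]^2q^{r\ell}\prod_{i=1}^n\frac{1-z_i^\ell}{1-z_i},\qquad \sigma(z)=V_2(z,z^{-1}).$$
The bracket $\langle\cdot\rangle$ means: expand in $q$ and take the constant term in the $z$-variables. With $z_3=(z_1z_2)^{-1}$, set
$$\mathcal A=\frac{\kappa}{12}+\frac1{12t}+\frac18\Big\langle\frac{V_4(z_1,z_1^{-1},z_2,z_2^{-1})}{\sigma(z_1)\sigma(z_2)}\Big\rangle-\frac1{12}\Big\langle\frac{V_3(z_1,z_2,z_3)^2}{\sigma(z_1)\sigma(z_2)\sigma(z_3)}\Big\rangle-\frac{\langle D\sigma/\sigma\rangle^2}{8\,Dt}.$$

**Theorem A.** *For every $(S,L)$ we have $n^i_\delta=0$ for $i>\delta$, and*
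$$\widetilde N_{S,L}(t)=\frac{(t/q)^{\chi(L)}\,B_1^{K^2}B_2^{LK}}{(\widetilde\Delta\, Dt/q^2)^{\chi(\mathcal O_S)/2}},\tag{1.1}$$
*where*
$$B_1=\Big(\frac{\widetilde\Delta\,Dt}{t^2}\Big)^{1/24}\exp\int_0^q\mathcal A\,Dt\,\frac{dq}q,\qquad B_2=\exp\Big(\frac12\Big\langle\log\frac{\sigma(z)}q\Big\rangle\Big).$$

At $y=1$ these formulas give $B_1=1-q-5q^2+39q^3+\cdots$ and $B_2=1+5q+2q^2+35q^3+\cdots$, in agreement with [Gö].

Call $\Delta$ *smooth* if its toric surface $S$ is smooth. Its line bundle $L$ is then $\delta$-very ample exactly when all edges have lattice length at least $\delta$ [DR].

**Theorem B.** *If $\Delta$ is smooth and $L$ is $\delta$-very ample, then $N^{\Delta,\delta}(y)=\widetilde N^\delta(y)$.*

This is Conjecture 2.12 of [BG1]. We do not treat the larger ranges conjectured for special surfaces, such as $d\ge\delta/2+1$ on the plane.

Call $\Delta$ *horizontal* if it is smooth, has horizontal top and bottom edges, and all its other edges have directions $(n,1)$ with $n\in\mathbb Z$. This is the class studied in [BM]. Let $\widetilde{BG}_j$ be the refined count of irreducible tropical curves of genus $j$, multiplied by $y^{g-j}(1-y)^{-LK+2j-2}$ as in [BM]. Put $\Sigma_k=\sum_{r,\ell\ge1}r^ky^{r\ell}$.

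**Theorem C.** *There are universal series $\mathsf A_1,\dots,\mathsf A_4\in y\,\mathbb Q[\frac u{1+u}][[y]]$ with the following property. If $\Delta$ is horizontal and its edges are sufficiently long in terms of $i$ alone, then*
$$\sum_{j\ge0}\widetilde{BG}_j\,u^j\equiv(1+u)^g\exp\big(\mathsf A_1L^2+\mathsf A_2LK+\mathsf A_3K^2+\mathsf A_4c_2\big)\pmod{y^{i+1}}.$$
*The right side is $u^g(1-y)^{L^2}$ times (1.1) at $t=1/(\kappa u)$, where each $y$-coefficient is read as a rational function of $u$. In particular,*
$$\mathsf A_1=-\Sigma_1u^3+O(u^4),\qquad \mathsf A_2=2\Sigma_1u^2-(2\Sigma_1+3y\partial_y\Sigma_1+\Sigma_2)u^3+O(u^4).$$
*Consequently the quasi-modularity in [BM, Conjecture 1.1] already fails in some genus at most three.*

### 1.4. Method

We express both invariants through one function, the generating series $W$ of the elevators of floor diagrams. The tropical count is obtained from $W$ by Lagrange inversion. The Hilbert scheme side leads to $W$ through an exact constant-term identity, Theorem 3.1, which we prove by computing a trace in two bases.

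Our clusters are a version of the long-edge graphs of [FM, BCK, Liu, GK]. The trace identity is suggested by the self-mirror property of the Hilbert scheme of the plane. Macdonald polynomials were used to determine other universal series of Hilbert schemes by Göttsche and Mellit [GM].

## 2. Saddle points and clusters

### 2.1. A formal expansion

Let $J$ be a finite set and
$$W=\sum_{m\in J}x_m+W_+,\qquad W_+=\sum_ew_ex^e.$$
Here the $x^e$ are monomials of degree at least two, finitely many in each degree, and the $w_e$ are indeterminates. Subscripts denote logarithmic derivatives: $W_m=x_m\partial W/\partial x_m$, and so on. Let $(W^{mn})$ be the inverse of the matrix $(W_{mn})$.

The equations $W_m(x)=E_m$ have a unique formal solution $x_m(E)=E_m(1+O(E))$. Write $\partial_m=\partial/\partial E_m$, and define
$$\mathcal Z(E,\hbar)=\sum_{\alpha\in\mathbb N^J}\Big(\prod_m\prod_{j=0}^{\alpha_m-1}(E_m-j\hbar)\Big)[x^\alpha]e^{W_+/\hbar}.$$
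For $n\in\mathbb N^J$ we then have
$$[x^n]e^{W/\hbar}=\frac{\mathcal Z(\hbar n,\hbar)}{\prod_m n_m!\,\hbar^{n_m}}.\tag{2.1}$$

**Lemma 2.1.** *We have $\hbar\log\mathcal Z=\Phi_0+\hbar\Phi_1+\hbar^2\Phi_2+\cdots$, with no negative powers of $\hbar$. At $x=x(E)$,*
$$\partial_m\Phi_0=\log(E_m/x_m),\qquad \Phi_1=-\tfrac12\log\det(W_{mn}/E_m),$$
*and, summing over repeated indices,*
$$\Phi_2=\sum_m\frac1{12E_m}+\frac18W_{abcd}W^{ab}W^{cd}-W_{abc}W_{a'b'c'}\Big(\frac1{12}W^{aa'}W^{bb'}+\frac18W^{ab}W^{a'b'}\Big)W^{cc'}.$$

*Proof.* We may assume that there are finitely many $e$. Fix $E\in\mathbb Q_{>0}^J$ and let $\hbar\to0^+$ through values for which $n=E/\hbar$ is integral. The left side of (2.1) is a Cauchy integral of $\exp\big(\hbar^{-1}(W-\sum E_m\log x_m)\big)$.

For $w=0$, the modulus of the integrand on the torus $|x_m|=E_m$ has a unique maximum, at the nondegenerate critical point $x=E$. So for $w$ in a small complex polydisc, the saddle-point method at $x(E)$ gives an asymptotic expansion of $\log\mathcal Z$, uniform in $w$. Its first three terms are the standard ones, minus their values at $w=0$. They give the stated formulas, with $\Phi_0=W-\sum E_m\big(1+\log(x_m/E_m)\big)$.

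By Cauchy's estimates, the expansion can be differentiated in $w$. Each Taylor coefficient of $\log\mathcal Z$ in $w$ is a polynomial in $E$ and $\hbar^{\pm1}$, so it equals its asymptotic expansion. ∎

### 2.2. Clusters

An *elevator* is a pair $e=(I,r)$, where $I\subset\mathbb Z$ is a nonempty finite interval and $r\ge1$ is its weight. Put
$$x^e=\prod_{m\in I}x_m^r,\qquad \delta(e)=r|I|-1.$$
Call $e$ *long* if $\delta(e)>0$, and *heavy* if $r\ge2$. A *cluster* $\Gamma$ is a nonempty finite multiset of long elevators whose intervals have a connected intersection graph. Its support is the union of these intervals. Put $\delta(\Gamma)=\sum\delta(e)$ and $w^\Gamma=\prod w_e$.

Apply §2.1 to the long elevators in an interval $J$. The series $\mathcal Z$ factors whenever $W_+$ is a sum of two parts in disjoint sets of variables. Hence
$$\hbar\log\mathcal Z=\sum_{\Gamma\text{ in }J}w^\Gamma\varphi_\Gamma(E,\hbar),\qquad \varphi_\Gamma=\varphi^0+\hbar\varphi^1+\hbar^2\varphi^2+\cdots.\tag{2.2}$$
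The polynomial $\varphi_\Gamma$ is homogeneous of degree $\delta(\Gamma)+1$ and involves only the $E_m$ with $m$ in the support. It is independent of $J$ and compatible with translations and reflections.

Suppose that $\Gamma$ has support $[0,\ell]$. Let $\iota_-$ be $1$ if a heavy elevator of $\Gamma$ contains $0$, and $0$ otherwise. Define $\iota_+$ in the same way at $\ell$. Put
$$\theta=\tfrac12-\iota_-,\qquad d_\Gamma=1-\ell-\iota_--\iota_+.$$
Since $\ell\le\sum(|I|-1)$, we have $\ell\le\delta(\Gamma)$, with strict inequality if some elevator is heavy. Therefore
$$d_\Gamma\ge-\delta(\Gamma).\tag{2.3}$$

The *tropical weights* are $w_e=[r]^2/r$. The symbol $\sum^*$ denotes the sum over all clusters whose support has minimum $0$, each multiplied by its tropical weight $w^\Gamma$.

For such a cluster, put $f_\Gamma(t)=\varphi_\Gamma\big((t-m\epsilon_1)_m,\epsilon_2\big)$. Let $\hat f_\Gamma$ be the homogeneous polynomial in $t,\epsilon_1,\epsilon_2$ determined by
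$$\hat f_\Gamma(t)-\hat f_\Gamma(t-\epsilon_1)=\epsilon_1f_\Gamma(t),\qquad \hat f_\Gamma(\ell\epsilon_1)=0.$$
It has degree $\delta(\Gamma)+2\ge3$. Define
$$\mathcal F(t,\epsilon_1,\epsilon_2)=\frac\kappa{12}\,t\epsilon_2^2+\sum\nolimits^*\hat f_\Gamma(t-\iota_-\epsilon_1)=\sum_{i,j}F_{ij}(t)\,\epsilon_1^i\epsilon_2^j.$$
By homogeneity, $F_{ij}(0)=0$ for $i+j\le2$.

From now on, functions of $E$ under $\sum^*$ are evaluated at $E_m=t$, and a prime denotes $d/dt$. Put
$$u_0=\varphi^0,\qquad u_1=\sum_m m\,\partial_m\varphi^0,\qquad u_2=\sum_{m,n} mn\,\partial_m\partial_n\varphi^0.$$
The Euler–Maclaurin formula gives
$$\partial_t\hat f_\Gamma(t-\iota_-\epsilon_1)=\big(1+\theta\epsilon_1\partial_t+\tfrac1{12}\epsilon_1^2\partial_t^2+\cdots\big)f_\Gamma(t).$$
It follows that
$$\begin{gathered}
F_{00}'=\sum\nolimits^*u_0,\qquad F_{01}'=\sum\nolimits^*\varphi^1,\qquad F_{02}'=\frac\kappa{12}+\sum\nolimits^*\varphi^2,\\
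F_{10}'=\sum\nolimits^*(\theta u_0'-u_1)=\tfrac12\sum\nolimits^*d_\Gamma u_0',\qquad F_{11}=\tfrac12\sum\nolimits^*d_\Gamma\varphi^1,\\
F_{20}'=\sum\nolimits^*\big(\tfrac1{12}u_0''-\theta u_1'+\tfrac12u_2\big).
\end{gathered}\tag{2.4}$$
To obtain the two expressions containing $d_\Gamma$, average over the reflection $m\mapsto\ell-m$.

**Lemma 2.2.** *We have*
$$F_{00}''=\log(t/q),\qquad F_{01}'=-\tfrac12\langle\log(\sigma/t)\rangle,\qquad F_{02}'=\mathcal A,$$
$$\sum\nolimits^*\sum_{m,n}z^{m-n}\partial_m\partial_n\varphi^0=\frac1t-\frac1{\sigma(z)}.\tag{2.5}$$

*Proof.* Work to a fixed order in $t$. Apply Lemma 2.1 to the elevators on the circle $J=\mathbb Z/M$, with tropical weights and $M$ large. Each relevant cluster lifts to $\mathbb Z$ and has $M$ translates. So $\Phi_j=M\sum^*\varphi^j$ at $E_m=t$.

At this point all $x_m$ are equal by symmetry, and the equation $W_m=t$ says that $x_m=q$. For $M$-th roots of unity $z_i$,
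$$\sum_{m_1,\dots,m_n}W_{m_1\dots m_n}\prod_i z_i^{m_i}=\begin{cases}M\,V_n(z_1,\dots,z_n)&\text{if }\prod z_i=1,\\0&\text{otherwise.}\end{cases}$$
In particular, the circulant matrix $(W_{mn})$ has eigenvalues $\sigma(z)$.

Now write the formulas of Lemma 2.1 in the Fourier basis. For $M$ large, averages over roots of unity are constant terms. For the last term of $\Phi_2$, use $V_3(z,z^{-1},1)=D\sigma(z)$ and $\sigma(1)=Dt$. For (2.5), use $\partial_m\partial_n\Phi_0=\delta_{mn}/E_m-W^{mn}$. ∎

## 3. An identity on the Hilbert scheme of the plane

For an integer combination of monomials $w$, put
$$\phi\Big(\sum n_ww\Big)=\prod\Big(\frac{1-yw}{1-w}\Big)^{n_w}.$$
A bar inverts all monomials. For a partition $\lambda$, let $\mathsf O_\lambda=\sum_i\sum_{j=1}^{\lambda_i}\rho^{i-1}\tau^{j-1}$. The cotangent character of $(\mathbb C^2)^{[n]}$ at the fixed point $\lambda$ is
$$\Omega_\lambda=\rho\tau\mathsf O_\lambda+\overline{\mathsf O}_\lambda-(1-\rho)(1-\tau)\mathsf O_\lambda\overline{\mathsf O}_\lambda.$$
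Define
$$Z(\mu,\rho,\tau)=\sum_\lambda p^{|\lambda|}\phi(\Omega_\lambda-\mu\overline{\mathsf O}_\lambda).$$
Transposing partitions shows that $Z$ is symmetric in $\rho$ and $\tau$.

Put $\beta=y\tau$. For $n\in\mathbb Z$, let $\gamma_n(w)=(\beta w;\tau)_n/(\tau w;\tau)_n$. Explicitly, for $n\ge0$,
$$\gamma_n(w)=\prod_{j=1}^n\frac{1-y\tau^jw}{1-\tau^jw},\qquad \gamma_{-n}(w)=\prod_{j=0}^{n-1}\frac{1-\tau^{-j}w}{1-y\tau^{-j}w}.$$
Using the $q$-binomial theorem, set
$$G(v)=\sum_{n\ge0}\gamma_n(1)v^n=\exp\sum_{r\ge1}\frac{1-\beta^r}{1-\tau^r}\frac{v^r}r,\qquad \mathcal K(v)=\frac{G(pv)\,G(v/(yp))}{G(v)\,G(v/y)}.$$
For integers $k,s\ge1$, define the Laurent polynomial in $p$
$$\mathcal C_{k,s}=[z_1^s\cdots z_k^s]\ \prod_iG(z_i)\prod_{i<j}\mathcal K(z_j/z_i).$$

**Theorem 3.1.** *Each $p$-coefficient of $Z(\rho^k,\rho,\tau)$ is regular at $\rho=\tau^s$, and*
$$Z(\rho^k,\rho,\tau)\big|_{\rho=\tau^s}=\frac{G(p)^k\,(yp)^{s\binom k2}}{\prod_{j=1}^k\gamma_{sj}(1)}\ \mathcal C_{k,s}.$$

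*Proof.* Introduce indeterminates $b,a_1,\dots,a_k$. Work in the valued field $\mathbb Q(b,a)((\tau))$, with $\beta=b\tau^{-M}$ for a large integer $M\ge2$. This loses no information, since $\beta$ and $\tau$ remain algebraically independent. For $\nu\in\mathbb Z^k$, put $|\nu|=\sum\nu_i$ and $\|\nu\|=\max|\nu_i|$. Define
$$C_\nu=\prod_i\gamma_{\nu_i}(a_i),\qquad G_a(v)=\sum_{n\in\mathbb Z}\gamma_n(a)v^n,\qquad R(\xi)=\prod_{i,j=1}^k\gamma_s(\xi_i/\xi_j).$$
The valuation of $\gamma_n(a)$ is bounded below for $n\ge0$ and equals $(M+1)|n|$ for $n<0$. So for fixed $|\nu|$,
$$\operatorname{val}C_\nu\ge(M+1)\|\nu\|-O(1).\tag{3.1}$$
Steps 1–3 prove the following identity, coefficientwise in $p$:
$$\sum_{\nu\in\mathbb Z^k}p^{|\nu|}C_\nu\,R(a_1\tau^{\nu_1},\dots,a_k\tau^{\nu_k})=y^{s\binom k2}\,\mathcal C_{k,s}\prod_iG_{a_i}(p).\tag{3.2}$$

**Step 1: two commuting triangular matrices.** Write $\nu\preceq\nu'$ if $z^{\nu'-\nu}$ is a monomial in the ratios $z_{i+1}/z_i$. Intervals in this order are finite, so triangular matrices indexed by $\mathbb Z^k$ can be multiplied. Let $T_{z_i}$ be the shift $z_i\mapsto\tau z_i$. Consider the deformed Macdonald operator
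$$\mathcal D=\sum_ia_i\beta^{i-k}A_i(z)T_{z_i},\qquad A_i(z)=\prod_{j\ne i}\frac{\beta z_i-z_j}{z_i-z_j},$$
expanded in the ratios $z_{i+1}/z_i$. It is triangular on the monomials $z^\nu$, with distinct diagonal entries $\sum_i a_i\tau^{\nu_i}$.

Define a second matrix by
$$\mathcal B(z,w)=\sum_{\nu',\nu}\mathcal B_{\nu'\nu}z^{\nu'}w^{-\nu}=\prod_iG_{a_i}(z_i/w_i)\prod_{i<j}\frac{G(z_j/w_i)\,G(w_j/(yz_i))}{G(w_j/w_i)\,G(w_j/(yw_i))}.$$
It is triangular, with diagonal entries $C_\nu$. We claim that it commutes with $\mathcal D$.

Compute with power series in the $w_{i+1}/w_i$ whose coefficients are Laurent series in the $v_i=z_i/w_i$ converging at $\operatorname{val}v_i=1$. There $G_a(v_i)$ and $G_a(\tau v_i)$ both converge, and $1-\beta v_i$ is invertible. Comparing coefficients gives
$$a\,G_a(\tau v)=\frac{1-v}{1-\beta v}\,G_a(v).$$
The series $G(v)$ satisfies this equation with $a=1$, and $G(1/(yv))$ satisfies it with $a=\beta^{-1}$. Applying these equations to each factor of $\mathcal B$, we find
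$$\sum_ia_i\beta^{i-k}A_i(z)\,T_{z_i}\mathcal B=\mathcal B\sum_iA_i(z)\prod_j\frac{w_j-z_i}{w_j-\beta z_i},$$
$$\sum_ja_j\beta^{j-k}\,T_{w_j}^{-1}\big(A_j(w)\mathcal B\big)=\mathcal B\sum_j\prod_{i\ne j}\frac{w_j-\beta w_i}{w_j-w_i}\prod_i\frac{w_j-z_i}{w_j-\beta z_i}.$$
The left sides are the generating series of the matrices $\mathcal D\mathcal B$ and $\mathcal B\mathcal D$. The right sides agree, by the residue theorem applied to
$$\prod_i\frac{(v-z_i)(v-\beta w_i)}{(v-\beta z_i)(v-w_i)}\,\frac{dv}v.$$
This proves the claim.

Let $P$ be the unitriangular matrix of eigenvectors of $\mathcal D$. Since the eigenvalues are distinct,
$$\mathcal B=P\operatorname{diag}(C_\nu)P^{-1}.$$
For fixed $\alpha$, the triangular recursion shows that $P_{\nu+\alpha,\nu}$ and $(P^{-1})_{\nu,\nu-\alpha}$ are fixed rational functions of $\xi_i=a_i\tau^{\nu_i}$. Their denominators are products of nonzero linear forms in $\xi$ over $\mathbb Z[\tau^{\pm1}]$. The $a_i$ are indeterminates, so the terms of such a form cannot cancel. Hence these entries have valuation at least $-c\|\nu\|-O(1)$, where $c$ is independent of $M$.

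**Step 2: the Pieri rule.** Let $h(z)$ be $(z_1\cdots z_k)^{-s}$ times the part of degree $sk$ of $\prod_iG(z_i)$. Regard it as a multiplication operator. We claim that
$$(P^{-1}hP)_{\nu\nu}=y^{-s\binom k2}R(\xi).\tag{3.3}$$
Both sides are rational functions of $\xi$. It therefore suffices to take $a_i=\beta^{k-i}$ and $\nu$ with $\nu_k$ and all $\nu_i-\nu_{i+1}$ large. For this choice of $a$, the operator $\mathcal D$ is Macdonald's operator. The columns of $P$ indexed by partitions are the Macdonald polynomials with parameters $(\tau,\beta)$.

Thus the left side of (3.3) is the Pieri coefficient $\varphi_{(\nu+s^k)/\nu}$ of [Mac, VI, (6.24)(i)]. By [Mac, VI.6, Example 2(a)], this coefficient is
$$\prod_{i\le j}\gamma_s(\xi_i/\xi_j)\prod_{i<j}\gamma_{-s}\big(\xi_i/(\beta\xi_j)\big).$$
Since $\gamma_{-s}(w/\beta)=y^{-s}\gamma_s(1/w)$, we obtain (3.3).

**Step 3: the trace.** Fix $n$ and consider
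$$\sum_{|\nu|=n}\ \sum_{\nu'\preceq\nu\preceq\nu''}h_{\nu'\nu''}\,P_{\nu''\nu}\,C_\nu\,(P^{-1})_{\nu\nu'}.$$
Since $h$ is a Laurent polynomial, the differences $\nu-\nu'$ and $\nu''-\nu$ range over a finite set. By (3.1) and Step 1, the sum converges unconditionally once $M$ is large in terms of $k$ and $s$.

Summing first over $\nu'$ and $\nu''$ gives $\sum_{|\nu|=n} C_\nu(P^{-1}hP)_{\nu\nu}$. Summing first over $\nu$ gives $\sum_{|\nu'|=n} h_{\nu'\nu''}\mathcal B_{\nu''\nu'}$. The latter is the coefficient of $p^nz^0$ in
$$h(z)\,\mathcal B(pz,z)=h(z)\prod_iG_{a_i}(p)\prod_{i<j}\mathcal K(z_j/z_i).$$
Together with (3.3), this proves (3.2).

**Step 4: specialization.** Introduce a variable $\eta$ and put
$$U_\nu(a,\eta)=C_\nu\prod_{i,j}\frac{\gamma_{s+\nu_i-\nu_j}(\eta a_i/a_j)}{\gamma_{\nu_i-\nu_j}(a_i/a_j)}.$$
Then $U_\nu(a,1)=C_\nu R(a\tau^\nu)$.

The denominators of $U_\nu\prod_{i<j}(a_i-a_j)$ are products of monomials, factors $1-b\tau^lw$, and factors $1-\tau^lw$ with $l\ne0$. Here $w$ denotes a monomial in $a,\eta$. The sum $U_O$ of the $U_\nu$ over an $S_k$-orbit $O$ is symmetric in $a$, so its simple poles along $a_i=a_j$ cancel. Thus $U_O$ is regular at $a=(1,\dots,1)$, $\eta=1$, and evaluation at this point commutes with expansion in $\tau$. Since $G_1=G$, identity (3.2) gives
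$$\sum_Op^{|O|}U_O(1,1)=y^{s\binom k2}\,\mathcal C_{k,s}\,G(p)^k,\tag{3.4}$$
where $|O|$ is the common value of $|\nu|$ on $O$.

We now evaluate $U_O(1,1)$ along the curve $a_i=\eta^{i-k}$. Put $\rho=\tau^s\eta$ and $\lambda_i=\nu_i+s(k-i)$. On this curve $U_\nu$ contains the factors $\gamma_{\lambda_k}(1)$ and $\gamma_{\lambda_i-\lambda_{i+1}}(1)$. So it vanishes unless $\lambda$ is a partition.

Define
$$\mathsf N(\Xi,\rho)=\frac\tau{1-\tau}\big((1-\rho)\Xi\overline\Xi-\Xi\big),\qquad \Xi_\lambda(\rho)=\sum_{i=1}^k\rho^{i-k}\tau^{\lambda_i}.$$
Since $\gamma_n(w)=\phi\big(\tau w\frac{1-\tau^n}{1-\tau}\big)$, on our curve
$$U_\nu=\phi\big(\mathsf N(\Xi_\lambda(\rho),\rho)-\mathsf N(\Xi_\emptyset(\eta),\eta)\big).$$
Substituting $\mathsf O_\lambda=\rho^{k-1}(\Xi_\emptyset-\Xi_\lambda)/(1-\tau)$ and $(1-\rho)\overline\Xi_\emptyset=1-\rho^k$, we get
$$\Omega_\lambda-\rho^k\overline{\mathsf O}_\lambda=\mathsf N(\Xi_\lambda(\rho),\rho)-\mathsf N(\Xi_\emptyset(\rho),\rho),\qquad \mathsf N(\Xi_\emptyset(\rho),\rho)=-\frac\tau{1-\tau}\sum_{j=1}^k\rho^j.$$
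Hence
$$U_\nu=\phi(\Omega_\lambda-\rho^k\overline{\mathsf O}_\lambda)\prod_{j=1}^k\gamma_{sj}(\eta^j).$$
Partitions with more than $k$ rows contribute zero to $Z(\rho^k,\rho,\tau)$, because $\rho^k\overline{\mathsf O}_\lambda$ then contains the monomial $1$. Finally, $|\lambda|=|\nu|+s\binom k2$. Letting $\eta\to1$ and applying (3.4) proves the theorem. ∎

## 4. Proof of Theorem A

Put $X(\zeta)=\frac{1-e^{-\zeta}}{1-ye^{-\zeta}}$. Let $\tau_i$ and $l_j$ be the Chern roots of $T_{S^{[n]}}$ and $L^{[n]}$, and define
$$Z_{S,L}(\zeta)=\sum_np^n\int_{S^{[n]}}\prod_{i=1}^{2n}\frac{\tau_i}{X(\tau_i)}\prod_{j=1}^nX(\zeta+l_j).$$
The scheme $\mathcal C^{[n]}$ is the zero locus of a section of $L^{[n]}\boxtimes\mathcal O(1)$ on $S^{[n]}\times\mathbb P^\delta$. Riemann–Roch gives the following formula [GS1, Proposition 47; GS2, §2], which serves as the definition for arbitrary $L$:
$$\sum_n\chi_{-y}(\mathcal C^{[n]})p^n=\operatorname*{Res}_{\zeta=0}\frac{Z_{S,L}\,d\zeta}{(1-y)X^{\delta+1}}=[X^\delta]\frac{Z_{S,L}}{(1-X)(1-yX)}.\tag{4.1}$$

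Set
$$F(\zeta,\epsilon_1,\epsilon_2)=\epsilon_1\epsilon_2\log Z(e^{-\zeta},e^{-\epsilon_1},e^{-\epsilon_2}),\qquad \Lambda=\frac{yQ}{1-y}.$$
Call a series in $\mathbb Q(y)[Q][[\zeta,\epsilon_1,\epsilon_2]]$ *admissible* if it has order at least three and its homogeneous part of degree $d+2$ has $Q$-degree at most $d$, for every $d$. Its *top part* is the sum of the terms attaining this bound.

**Proposition 4.1.** *The series $F$ is a power series in $\zeta,\epsilon_1,\epsilon_2$. Modulo $(\epsilon_1,\epsilon_2)^3$,*
$$F=\frac{\zeta(\zeta-\epsilon_1-\epsilon_2)}2\log\big((1-p)(1-yp)\big)+\zeta\big(\mathrm{Li}_2(p)-\mathrm{Li}_2(yp)\big)+F^\flat,$$
*where $F^\flat$ is admissible with top part $\Lambda^{-2}\mathcal F(\Lambda\zeta,\Lambda\epsilon_1,\Lambda\epsilon_2)$.*

*Proof.* A priori, each $p$-coefficient of $F$ is a series of homogeneous rational functions. Such a function is determined by its values on the lines
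$$(\zeta,\epsilon_1,\epsilon_2)=(ks\hbar,s\hbar,\hbar),\qquad k,s\gg0.$$
On these lines Theorem 3.1 applies, with $\tau=e^{-\hbar}$. Put
$$c_r(\hbar)=\hbar\,\frac{1-y^r\tau^r}{1-\tau^r}=\frac{1-y^r}r+\frac{1+y^r}2\hbar+\frac{r(1-y^r)}{12}\hbar^2+\cdots,$$
$$\psi_r=p^r+(yp)^{-r}-1-y^{-r}.$$
Then $\hbar\log G(v)=\sum c_rv^r/r$ and $\hbar\log\mathcal K(v)=\sum c_r\psi_rv^r/r$. We have $\psi_1=1/(yQ)$. Moreover $\psi_r$ is a polynomial in $\psi_1$ of degree $r$. Expanding at $p=1$ shows that its constant term is zero and its linear coefficient is $r\frac{1-y^{-r}}{1-y^{-1}}$.

In $\mathcal C_{k,s}$, substitute $z_1=x_0/c_1$ and $z_{m+1}/z_m=x_m/(c_1\psi_1)$. The product becomes $e^{W/\hbar}$, where $W$ is the elevator series on $J=[0,k-1]$ with weights
$$\tilde w_{(I,r)}=\frac{c_r}{r\,(c_1\psi_1)^{r|I|}}\cdot\begin{cases}\psi_r&\text{if }0\notin I,\\ \psi_1^r&\text{if }0\in I.\end{cases}$$
Each $\tilde w_e$ is a polynomial in $Q$ of degree at most $\delta(e)$ over $\mathbb Q(y)[[\hbar]]$. At $\hbar=0$, its term of degree $\delta(e)$ is
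$$\begin{cases}0&\text{if $e$ is heavy and }0\in I,\\ \frac{[r]^2}r\Lambda^{\delta(e)}&\text{otherwise.}\end{cases}\tag{4.2}$$

The coefficient to be extracted is that of $x^n$, where $n_m=s(k-m)$. Thus $\hbar n_m=\zeta-m\epsilon_1$. By (2.1), Theorem 3.1 becomes
$$Z=G(p)^k\cdot\big((1-p)(1-yp)\big)^{s\binom k2}\cdot\prod_{m=0}^{k-1}\prod_{j=1}^{n_m}\frac{c_1(\hbar)}{c_1(j\hbar)}\cdot\mathcal Z(\hbar n,\hbar).$$
Apply $\epsilon_1\epsilon_2\log$ to the four factors.

The first two give
$$\zeta\sum_rc_r(\epsilon_2)\frac{p^r}r+\frac{\zeta(\zeta-\epsilon_1)}2\log\big((1-p)(1-yp)\big).$$
Modulo $\epsilon_2^3$, this equals the two explicit terms of the proposition plus $\frac1{12}(1-y)Q\,\zeta\epsilon_2^2=\frac\kappa{12}\Lambda\zeta\epsilon_2^2$.

By Faulhaber's formula, the third factor gives a power series of order at least three that is independent of $Q$. It is admissible with top part zero.

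For the fourth factor, use (2.2) and sum over the translates $\Gamma+j$ with $0\le j\le k-1-\ell$. In each fixed degree and for $k$ large, the result is
$$\sum_{\min\operatorname{supp}\Gamma=0}\Big(\tilde w^{\Gamma}\epsilon_1f_\Gamma(\zeta)+\tilde w^{\Gamma+1}\hat f_\Gamma(\zeta-\epsilon_1)\Big).$$
This series is admissible. By (4.2), its top part is $\sum^*\Lambda^{\delta(\Gamma)}\hat f_\Gamma(\zeta-\iota_-\epsilon_1)$. ∎

Since $F$ is symmetric in $\epsilon_1,\epsilon_2$, the proposition implies
$$F_{10}=F_{01},\qquad F_{20}=F_{02}.\tag{4.3}$$

For toric $S$, localization writes $Z_{S,L}$ as the nonequivariant limit of a product of copies of $Z$, one for each fixed point of $S$. Localization on $S$ itself then gives
$$\log Z_{S,L}(\zeta)=\int_SF\big(\zeta+c_1(L),\epsilon_1,\epsilon_2\big),$$
where $\epsilon_1,\epsilon_2$ now denote the Chern roots of $T_S$. By [EGL, Theorem 4.2], the left side is a universal linear function of $L^2,LK,K^2,c_2$. The Chern numbers of toric pairs span $\mathbb Q^4$, so the formula holds for all $(S,L)$.

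By Proposition 4.1,
$$\log Z_{S,L}=(g-1)\log\big((1-p)(1-yp)\big)+\sum_{d\ge1}P_d(Q)\,\zeta^d,$$
where $P_d$ is a polynomial of degree at most $d$. Insert this in (4.1), with $\zeta=(1-y)X+O(X^2)$. We see that $\sum_in_\delta^iQ^i$ has degree at most $\delta$, which is the asserted vanishing.

Only the top parts contribute to the coefficient of $X^\delta Q^\delta$, and $\Lambda\zeta=yQX+\cdots$. Therefore
$$\log\widetilde N_{S,L}(t)=\frac{L^2}2F_{00}''-LK\,F_{10}'+c_2\,(F_{11}-2F_{20})+K^2F_{20}.\tag{4.4}$$
By (4.3) and Lemma 2.2, the first two terms equal $\frac{L^2-LK}2\log(t/q)+LK\log B_2$.

For a K3 surface and $\delta\le g$, Göttsche and Shende [GS2, §1] proved that
$$\widetilde N^\delta=[q^{g-1}]\,\frac{t^{g-\delta}}{\widetilde\Delta}.$$
By the residue formula, this is the coefficient of $t^\delta$ in (1.1). Comparing with (4.4) and letting $g\to\infty$ gives
$$24\,(F_{11}-2F_{20})=\log\frac{t^2}{\widetilde\Delta\,Dt}.\tag{4.5}$$
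Now substitute $c_2=12\chi(\mathcal O_S)-K^2$ in (4.4). We obtain (1.1) with $\log B_1=F_{02}-(F_{11}-2F_{20})$. Since $F_{02}'=\mathcal A$ and $F_{02}(0)=0$, this proves Theorem A. ∎

## 5. Proof of Theorem B

Fix $\delta\ge1$. In this section, $\equiv$ means congruence modulo $t^{\delta+1}$. We write $\widetilde N_\Delta$ for the series $\widetilde N_{S,L}$ of a smooth polygon.

### 5.1. Floor diagrams

Let $\Delta$ be horizontal, with rows $0,\dots,a$ of lengths $\omega_0,\dots,\omega_a$. The floor diagram correspondence [BrM, BG1, BG2] describes $N_\Delta$ as follows.

Order the $a$ floors by their markings. They separate the remaining marked points into gaps $0,\dots,a$. A marked floor diagram consists of two pieces of data.

* Orderings of the left and right slopes of $\Delta$. These determine widths $\omega'\le\omega$.
* For each gap $m$, a word in elevators $(I,r)$ with $m\in I\subset[0,a]$. It lists the elevators marked in that gap.

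No heavy elevator may contain $0$ or $a$, and the total weight of the elevators containing $m$ must be $\omega'_m$. Elevators with $I=[0,a]$ represent vertical lines. The multiplicity of the diagram is $\prod[r]^2$. Its cogenus is $|\omega|=\sum\omega_m$ minus the number of elevators.

Let $W$ be the elevator series on $J=[0,a]$ with tropical weights, omitting the heavy elevators that contain $0$ or $a$. Then $W_m=\sum_{I\ni m}[r]^2x^e$. Summing over the orderings, we get
$$N_\Delta(t)=\sum_{\omega'}t^{|\omega|}\,[x^{\omega'}]\prod_{m=0}^a\frac1{1-W_m/t}.$$
By Lemma 2.1, we may put
$$H_\omega(E)=\prod_m\Big(\frac{E_m}{x_m}\Big)^{\omega_m}\det\Big(\frac{\partial\log x_m}{\partial\log E_n}\Big)=\exp\Big(\sum_m\omega_m\partial_m\Phi_0+2\Phi_1\Big).$$
The Lagrange–Good inversion formula [Good] says that $[x^\omega]\prod W_m^{n_m}=[E^{\omega-n}]H_\omega$. Hence
$$N_\Delta(t)=\sum_{\omega'}t^{|\omega-\omega'|}\sum_{0\le\alpha\le\omega'}t^{|\alpha|}\,[E^\alpha]H_{\omega'}.\tag{5.1}$$
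If $\min\omega_m\ge\delta$, the restriction $\alpha\le\omega'$ has no effect modulo $t^{\delta+1}$. In that case
$$N_\Delta(t)\equiv\Big(H_\omega\sum_{\omega'}x^{\omega-\omega'}\Big)\Big|_{E_m=t}.\tag{5.2}$$

**Proposition 5.1.** *We have $N_\Delta\equiv\widetilde N_\Delta$ in each of the following cases:*

*(a) $\Delta$ is a smooth quadrilateral whose edges have length at least $\delta$;*

*(b) $\Delta$ is horizontal and its edges are sufficiently long in terms of $\delta$.*

*Proof.* (a) After a lattice transformation, $\Delta$ is a horizontal trapezoid. There is only one ordering, and $\omega_m$ is affine in $m$. By the symmetry $m\mapsto a-m$ of $W$, we may replace every $\omega_m$ in $\log H_\omega(t)$ by $\bar\omega=(\omega_0+\omega_a)/2$.

The allowed translates of a cluster are $\Gamma+j$ with $\iota_-\le j\le a-\ell-\iota_+$. If $\delta(\Gamma)\le\delta$, there are $a+d_\Gamma$ of them, since this number is nonnegative by (2.3). So (2.4) gives
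$$\log N_\Delta\equiv\sum\nolimits^*(a+d_\Gamma)(\bar\omega u_0'+2\varphi^1)=a\bar\omega F_{00}''+2\bar\omega F_{10}'+2aF_{01}'+4F_{11}.$$
Here $L^2=2a\bar\omega$, $-LK=2\bar\omega+2a$, $K^2=8$ and $c_2=4$. By (4.3), the right side equals (4.4).

(b) Let $h_1,\dots,h_N$ be the heights of the vertices not on the top or bottom edge. Then
$$\omega_m=\omega^0_m-\sum_i(h_i-m)_+,$$
where $\omega^0$ is the width function of a smooth trapezoid. Compared with this trapezoid, a vertex at height $h$ changes $(L^2,LK,K^2,c_2)$ by $(-h^2,h,-1,1)$. So it changes (4.4) by
$$-\tfrac12h^2F_{00}''-hF_{10}'+F_{11}-3F_{20}.\tag{5.3}$$

We now compute the corresponding change in (5.2). By [BM, §4.2], the orderings with $|\omega-\omega'|\le\delta$ correspond to $N$-tuples of partitions of total size $|\omega-\omega'|$. The difference $\omega-\omega'$ is supported within distance $\delta$ of the $h_i$. These positions are far from $0$ and $a$, so (2.2) and Lemma 2.2 give $x_m\equiv q$ there. Hence
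$$\sum_{\omega'}x^{\omega-\omega'}\equiv\Pi^N,\qquad \Pi=\prod_{n\ge1}(1-q^n)^{-1}.$$
For $h$ large we have $\sum_{j\ge\iota_-}(h-m-j)_+=\frac12(h-m)^2+\theta(h-m)$. By (2.4), the vertex therefore changes $\log N_\Delta$ by
$$-\tfrac12h^2F_{00}''-hF_{10}'-C+\log\Pi,\qquad C=\sum\nolimits^*\Big(\frac12\sum_mm^2\partial_m\varphi^0-\theta u_1\Big).$$
In view of (5.3) and (4.5), it remains to prove that
$$24\,(C-F_{20})=\log\big(\Pi^{24}\,\widetilde\Delta\,Dt/t^2\big).\tag{5.4}$$

Both sides vanish at $q=0$. By (2.4),
$$(C-F_{20})'=\frac14\sum\nolimits^*\sum_{m,n}(m-n)^2\partial_m\partial_n\varphi^0-\frac1{12}F_{00}'''.$$
By (2.5), the double sum equals $\sigma_2/(Dt)^2$, where
$$\sigma_2=(z\partial_z)^2\sigma\big|_{z=1}=\frac16\sum_{r,\ell}r(\ell^4-\ell^2)[r]^2q^{r\ell}=\frac16D(Dt-\kappa t^2-t).$$
The last equality follows from Lemma 5.2 below. Using $F_{00}''=\log(t/q)$, we obtain
$$24\,D(C-F_{20})=\frac{D^2t}{Dt}-2\kappa t+1-\frac{2Dt}t.$$
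Since $D\log(\Pi^{24}\widetilde\Delta)=1-2\kappa t$, this proves (5.4). ∎

**Lemma 5.2.** $\sum_{r,\ell\ge1}\ell^3[r]^2q^{r\ell}=Dt-\kappa t^2$.

*Proof.* Let $\vartheta(u)=\sum_n(-1)^nq^{(n+1/2)^2/2}e^{(n+1/2)u}$, so that $\partial_u^2\vartheta=2D\vartheta$. Write $\vartheta_0=\partial_u\vartheta(0)$. Kronecker's identity [Za] is
$$\frac{\vartheta_0\,\vartheta(u+v)}{\vartheta(u)\vartheta(v)}=\tfrac12\coth\tfrac u2+\tfrac12\coth\tfrac v2-2\sum_{r,\ell\ge1}\sinh(ru+\ell v)q^{r\ell}.$$
Take the part that is odd in $v$, subtract its limit at $u=0$, and put $y=e^u$. This gives
$$-\kappa\sum_{r,\ell}[r]^2\sinh(\ell v)q^{r\ell}=\frac{\vartheta_0}{\vartheta(v)}\sum_{j\ge1}\frac{v^{2j}}{(2j)!}\Big(\frac{(2D)^j\vartheta(u)}{\vartheta(u)}-\frac{(2D)^j\vartheta_0}{\vartheta_0}\Big).$$
Put $A=D\log\vartheta_0$. The triple product formula gives $D\log\vartheta(u)=A-\kappa t$, and the heat equation gives $\vartheta(v)/\vartheta_0=v+Av^3/3+\cdots$. Comparing coefficients of $v^3$ proves the lemma. ∎

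### 5.2. Cutting and pasting

For an interval $I$, let $\Delta_I$ be the part of $\Delta$ whose height lies in $I$.

**Lemma 5.3.** *Let $\Delta$ be any convex lattice polygon whose rows at heights $c,\dots,c+\delta$ are nondegenerate segments with lattice endpoints. Then*
$$N_\Delta\,N_{\Delta_{[c,c+\delta]}}\equiv N_{\Delta_{[c,\infty)}}\,N_{\Delta_{(-\infty,c+\delta]}}.$$

*Proof.* We use Mikhalkin's lattice path algorithm [Mi, §7], with refined multiplicities as in [IM]. Order the lattice points by rows from bottom to top, and from left to right within each row. Then $N^{\Delta,j}$ is the sum of $\mu_+\mu_-$ over all increasing paths from the first point to the last that omit exactly $j$ lattice points.

The factor $\mu_+$ is computed recursively at the first left turn of the path. One either cuts off the triangle $T$ at that turn, with weight $[2\operatorname{Area}T]$, or completes it to a parallelogram inside $\Delta$, with weight $1$. The recursion must end at the left boundary path. The factor $\mu_-$ is defined in the same way on the right.

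Suppose that a path contains every lattice point of the row at height $h\in[c,c+\delta]$. By convexity, an increasing path never turns left at the left endpoint of this row. The recursion for $\mu_+$ therefore never moves that point, and it acts independently before and after it. The same holds for $\mu_-$ and the right endpoint. Hence $\mu_+\mu_-$ is a product of two factors. One depends only on the polygon and path at heights $\le h$, and the other only on those at heights $\ge h$.

A pair of paths omitting at most $\delta$ points in total has a common complete row among the $\delta+1$ given rows. Exchange the parts of the two paths above the lowest such row. This is a bijection between the pairs counted by the two sides, and it preserves both the weight and the number of omitted points. ∎

*Proof of Theorem B.* For a smooth polygon, put $\varrho(\Delta)=N_\Delta/\widetilde N_\Delta$ modulo $t^{\delta+1}$. It is invariant under lattice transformations. Let $T_d$ be the standard triangle of size $d$.

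Suppose that $\Delta'$ is obtained from a smooth polygon $\Delta$ by cutting off a corner $T_c$, and that all edges of $\Delta'$ have length at least $\delta$. Choose coordinates in which the corner is at the origin and its edges have directions $(0,1)$ and $(1,1)$. Lemma 5.3 gives
$$N_\Delta N_R\equiv N_{\Delta'}N_{T_{c+\delta}},$$
where $R$ is a trapezoid covered by Proposition 5.1(a). The total Chern numbers on the two sides agree, so by (4.4) the series $\widetilde N$ satisfy the same relation. Therefore
$$\varrho(\Delta)=\varrho(\Delta')\,\varrho(T_{c+\delta}).\tag{5.5}$$

Apply (5.5) to a large rectangle, with $c$ large. By Proposition 5.1, $\varrho(T_d)=1$ for all large $d$. By [BG1, Theorem 1.2], $N^{T_d,j}$ agrees with a polynomial in $d$ for $d\ge j$. Since $\widetilde N^j$ is also polynomial in $d$, we get $\varrho(T_d)=1$ for all $d\ge\delta$.

This proves the theorem for triangles, and Proposition 5.1(a) proves it for quadrilaterals. A smooth complete toric surface with at least five rays contains an invariant $(-1)$-curve. So its polygon $\Delta'$ is obtained by cutting a corner from a smooth polygon $\Delta$ with one edge fewer. If the edges of $\Delta'$ have length at least $\delta$, so do those of $\Delta$. The theorem follows from (5.5) by induction on the number of edges. ∎

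## 6. Proof of Theorem C

Put $t=T/\kappa=yT/(1-y)^2$. We first show that if $\Delta$ is horizontal and its edges are long in terms of $i$, then
$$N_\Delta(T/\kappa)\equiv\widetilde N_\Delta(T/\kappa)\pmod{y^{i+1}}\qquad\text{in }\mathbb Q[[T,y]].\tag{6.1}$$

**Removing the restriction in (5.1).** Write $x_m=y\bar x_m$ and $E_m=\bar E_m/\kappa$. The equations $W_m=E_m$ become
$$\bar E_m=\sum_{I\ni m}(1-y^r)^2y^{r(|I|-1)}\bar x^e=\begin{cases}\dfrac{\bar x_m}{1-\bar x_m}+\bar x_mP_m&\text{if }0<m<a,\\[2mm] \bar x_m+\bar x_mP_m&\text{if }m=0,a.\end{cases}$$
Here $P_m\in y\,\mathbb Q[\bar x][[y]]$, and its $y^j$-coefficient has degree at most $2j-1$.

Put $Y_m=\bar E_m/(1+\bar E_m)$ in the first case and $Y_m=\bar E_m$ in the second. The equations read, respectively,
$$Y_m=\bar x_m\big(1+(1-Y_m)(1-\bar x_m)P_m\big),\qquad Y_m=\bar x_m(1+P_m).$$
Let $\mathcal R\subset\mathbb Q[Y][[y]]$ be the ring of series whose $y^j$-coefficient has degree at most $3j$ for all $j$. By iteration, $\bar x_m/Y_m$ lies in $\mathcal R$ and is $1$ modulo $y$. Hence
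$$H_{\omega'}\in\mathcal R\cdot\prod_{0<m<a}(1+\bar E_m)^{\omega'_m-1}.$$
Since $y$ divides $t$, only orderings with $|\omega-\omega'|\le i$ matter in (5.1). For these, if $\min\omega_m>4i$, then modulo $y^{i+1}$ the series $H_{\omega'}$ is a polynomial of degree at most $\omega'_m$ in each $\bar E_m$. So (5.2) holds modulo $y^{i+1}$.

A cluster with support $[0,\ell]$ satisfies $w^\Gamma t^{\delta(\Gamma)}=O(y^\ell)$. The geometric part of the proof of Proposition 5.1(b) used only bounds on $\ell$ and on $|\omega-\omega'|$. It therefore applies modulo $y^{i+1}$ and gives (6.1).

**Universality.** A floor diagram contributes to $N_\Delta(T/\kappa)$ with $y$-order $|\omega-\omega'|+\sum r(|I|-1)$. Suppose this order is at most $i$. Then the diagram has no vertical line, and every gap contains an elevator with $|I|=1$. So the diagram is connected. Thus (6.1) becomes
$$\sum_{j=0}^g\widetilde{BG}_j\,T^{g-j}\equiv(1-y)^{L^2}\widetilde N_\Delta(T/\kappa)\pmod{y^{i+1}}.$$
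Modulo $y$ this equals $(1+T)^g$, by the computation of $H_\omega$ above.

Divide by $(1+T)^g$ and take logarithms. On the left, the $y$-coefficients are polynomials in $1/(1+T)$. The right side is linear in the four Chern numbers, because $g=\chi(L+K)$ on a toric surface. The Chern numbers of rectangles and pentagons with long edges span $\mathbb Q^4$. Hence the four coefficients $\mathsf A_1,\dots,\mathsf A_4$ lie in $y\,\mathbb Q[\frac1{1+T}][[y]]$. Setting $T=1/u$ gives the congruence in Theorem C.

**The first terms.** Put $v=q/y$. Shifting the summation index $\ell$ in the definitions of $t$ and $\sigma$ gives
$$T=\frac v{1-v}+R_0,\qquad \kappa\sigma=\frac v{(1-v)^2}+\widehat R(z),\qquad \langle\widehat R\rangle=R_1,$$
where $\widehat R\in yv\,\mathbb Q[v,z^{\pm1}][[y]]$ and
$$R_j=\sum_{r,\ell\ge1}r^j(yv)^{r\ell}\big(\ell(v^r-2+v^{-r})+v^r-v^{-r}\big).$$
By (4.3), (4.4) and Lemma 2.2,
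$$2\mathsf A_1=\log\frac{1+(1-v)R_0/v}{1+(1-v)R_0},\qquad 2\mathsf A_2=\Big\langle\log\frac{1+(1-v)^2\widehat R/v}{\big(1+(1-v)R_0/v\big)\big(1+(1-v)R_0\big)}\Big\rangle.$$
These are identities in $\mathbb Q[v][[y]]$, and $\frac u{1+u}=\frac{1-v}{1+(1-v)R_0}$. We may therefore expand at $v=1$. With $v=e^{-s}$,
$$s=u-\tfrac12u^2+O(u^3),\qquad R_0=-2s\Sigma_1+3s^2y\partial_y\Sigma_1+O(s^3),\qquad R_1=-2s\Sigma_2+O(s^2).$$
Since $2\mathsf A_1=s^2R_0+O(s^4)$ and $2\mathsf A_2=s^2R_1-2sR_0+O(s^4)$, we obtain the stated expansions.

**Failure of quasi-modularity.** Conjecture 1.1 of [BM] says that the genus $j$ asymptotic invariant, divided by the genus zero one, is a polynomial in $L^2$ and $LK$ with quasi-modular coefficients. Suppose this holds on $\mathbb P^1\times\mathbb P^1$ for all $j\le3$. On this surface $L^2$ and $LK$ are algebraically independent. Taking logarithms shows that $[u^3]\mathsf A_2$ is a sum of quasi-modular forms, and hence so is $\Sigma_2$.

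At $y=e^{-x}$ with $x\to0^+$, any such sum is a Laurent polynomial in $x$ up to an exponentially small error. But the Mellin transform of $\Sigma_2(e^{-x})$ is $\Gamma(s)\zeta(s)\zeta(s-2)$, in terms of the gamma and Riemann zeta functions. It has a pole at every negative odd integer. So the asymptotic expansion of $\Sigma_2(e^{-x})$ has infinitely many nonzero terms, a contradiction. ∎

## References

[BCK] F. Block, S. J. Colley, G. Kennedy, *Computing Severi degrees with long-edge graphs*, Bull. Braz. Math. Soc. 45 (2014).

[BD] F. Bastianelli, T. Dedieu, *The Göttsche conjecture and the Göttsche–Yau–Zaslow formula*, arXiv:2611.20847.

[BG1] F. Block, L. Göttsche, *Refined curve counting with tropical geometry*, Compos. Math. 152 (2016); arXiv:1407.2901.

[BG2] F. Block, L. Göttsche, *Fock spaces and refined Severi degrees*, IMRN (2016).

[BJ] E. Brugallé, A. Jaramillo Puentes, *Polynomiality properties of tropical refined invariants*, arXiv:2011.12668.

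[BM] T. Blomme, G. Mével, *Asymptotic computations of tropical refined invariants in genus 0 and 1*, arXiv:2403.17474.

[BrM] E. Brugallé, G. Mikhalkin, *Floor decompositions of tropical curves: the planar case*, Proc. Gökova Geometry–Topology Conference 2008.

[DR] S. Di Rocco, *Generation of $k$-jets on toric varieties*, Math. Z. 231 (1999).

[EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).

[FM] S. Fomin, G. Mikhalkin, *Labeled floor diagrams for plane curves*, J. Eur. Math. Soc. 12 (2010).

[Good] I. J. Good, *Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes*, Proc. Cambridge Philos. Soc. 56 (1960).

[Gö] L. Göttsche, *A conjectural generating function for numbers of curves on surfaces*, Comm. Math. Phys. 196 (1998).

[GK] L. Göttsche, B. Kikwai, *Refined node polynomials via long edge graphs*, arXiv:1511.02726.

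[GM] L. Göttsche, A. Mellit, *Refined Verlinde and Segre formula for Hilbert schemes*, arXiv:2210.01059.

[GS1] L. Göttsche, V. Shende, *Refined curve counting on complex surfaces*, Geom. Topol. 18 (2014); arXiv:1208.1973.

[GS2] L. Göttsche, V. Shende, *The $\chi_{-y}$-genera of relative Hilbert schemes for linear systems on Abelian and K3 surfaces*, Algebr. Geom. 2 (2015); arXiv:1307.4316.

[IM] I. Itenberg, G. Mikhalkin, *On Block–Göttsche multiplicities for planar tropical curves*, IMRN (2013).

[Kl] S. Kleiman, *Curve counting à la Göttsche*, arXiv:1302.1439.

[KST] M. Kool, V. Shende, R. Thomas, *A short proof of the Göttsche conjecture*, Geom. Topol. 15 (2011).

[Liu] F. Liu, *A combinatorial analysis of Severi degrees*, arXiv:1304.1256.

[Mac] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[Mé] G. Mével, *Universal polynomials for tropical refined invariants in genus 0*, arXiv:2312.16871.

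[Mi] G. Mikhalkin, *Enumerative tropical algebraic geometry in $\mathbb R^2$*, J. Amer. Math. Soc. 18 (2005).

[NPS] J. Nicaise, S. Payne, F. Schroeter, *Tropical refined curve counting via motivic integration*, Geom. Topol. 22 (2018).

[Tz] Y.-J. Tzeng, *A proof of the Göttsche–Yau–Zaslow formula*, J. Differential Geom. 90 (2012).

[Za] D. Zagier, *Periods of modular forms and Jacobi theta functions*, Invent. Math. 104 (1991).
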